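\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\A{\mathcal{A}}
\renewcommand{\L}{\mathrm{L}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Trilinear forms with several kernels]{Boundedness of trilinear singular Brascamp--Lieb forms with several kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\L^p$ estimates for trilinear singular Brascamp--Lieb forms on the plane with any number of Calder\'on--Zygmund kernels and arbitrary matrices of full rank. For two kernels and matrices of lower rank we decide boundedness on $\L^3$, except for one family modelled on the tensor product of two bilinear Hilbert transforms with different slopes. Outside that family this answers a question of Bernicot and Durcik.
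\end{abstract}

\maketitle

\section{Introduction}

Let $V=\{\xi=(\xi_1,\xi_2,\xi_3)\in(\R^d)^3:\xi_1+\xi_2+\xi_3=0\}$. A bounded function $m$ on $V$ defines a trilinear form on Schwartz functions by
\[
\Lambda_m(F_1,F_2,F_3)=\int m(\xi)\widehat{F_1}(\xi_1)\widehat{F_2}(\xi_2)\widehat{F_3}(\xi_3)\,d\xi_1d\xi_2 .
\]
For a proper subspace $\Gamma\subset V$, let $\M(\Gamma)$ consist of the functions of $\zeta\in V/\Gamma$ which are smooth away from the origin and for which
\[
\|m\|_N=\max_{|\alpha|\le N}\sup_{\zeta\ne0}|\zeta|^{|\alpha|}|\partial^\alpha m(\zeta)|
\]
is finite for every $N$. The case $\Gamma=\{0\}$ is the subject of the Coifman--Meyer theorem \cite{CM}. For $d=1$ a generic line $\Gamma$ leads to the bilinear Hilbert transform of Lacey and Thiele \cite{LT}. For $d=2$ the planes $\Gamma$ were treated by Demeter and Thiele \cite{DT} and Kova\v{c} \cite{Kov}. A generic hyperplane leads to the triangular Hilbert transform, which was recently bounded on $\L^3$ in \cite{OAI}, and in the open Banach range by Li, Liu, Wang and Wu \cite{LLWW}.

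Much less is known about products of such symbols. Muscalu, Pipher, Tao and Thiele \cite{MPTT} showed that the tensor product of two paraproducts is bounded, while the tensor square of the bilinear Hilbert transform is not. The mixed product was estimated by Silva \cite{Sil} and by Benea and Muscalu \cite{BM}. Bernicot and Durcik \cite{BD} bounded a product of two twisted paraproduct symbols on the plane. They posed the problem of studying
\begin{equation}\label{sbl}
\int_{\R^6}F_1(x+A_1s+B_1t)F_2(x+A_2s+B_2t)F_3(x)K_1(s)K_2(t)\,dxdsdt
\end{equation}
for arbitrary real $2\times2$ matrices $A_i,B_i$ and Calder\'on--Zygmund kernels $K_1,K_2$. This is the problem we address.

The symbol of \eqref{sbl} is a product $m_1m_2$ with $m_i\in\M(\Gamma_i)$, where
\[
\Gamma_1=\{A_1^T\xi_1+A_2^T\xi_2=0\},\qquad \Gamma_2=\{B_1^T\xi_1+B_2^T\xi_2=0\}.
\]
Here $\Gamma_1$ is a plane if $s\mapsto(A_1s,A_2s)$ has full rank and a hyperplane if it has rank one, and likewise for $\Gamma_2$.

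Throughout, $p=(p_1,p_2,p_3)\in[1,\infty]^3$ satisfies $\sum_j1/p_j=1$. A tuple $(\Gamma_1,\dots,\Gamma_r)$ of proper subspaces is \emph{bounded at $p$} if there are $C$ and $N$ such that
\begin{equation}\label{bdd}
|\Lambda_{m_1\cdots m_r}(F_1,F_2,F_3)|\le C\prod_{i=1}^r\|m_i\|_N\prod_{j=1}^3\|F_j\|_{p_j}
\end{equation}
for all $m_i\in\M(\Gamma_i)$. If \eqref{bdd} fails, the Banach--Steinhaus theorem gives a single choice of symbols whose form is not bounded at $p$. We call the tuple \emph{unbounded} if it is bounded at no $p$.

\begin{theorem}\label{thm:main}
Every finite tuple of proper subspaces of dimension at most two is bounded at $(3,3,3)$. If $d=2$, it is bounded at every $p$ with $2<p_1,p_2,p_3<\infty$. In particular, \eqref{sbl} is bounded in this range whenever $s\mapsto(A_1s,A_2s)$ and $t\mapsto(B_1t,B_2t)$ have full rank.
\end{theorem}

No transversality is assumed, either between the subspaces or with respect to the subspaces $\{\xi_j=0\}$. The next theorem shows that dimension two cannot be replaced by three, and it treats the matrices of rank one in \eqref{sbl}.

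Call a subspace \emph{nondegenerate} if each projection $\pi_j\xi=\xi_j$ is injective on it. For a subspace $U\subset\R^d$ put $V_U=V\cap U^3$, and write $P_u=V_{\R u}$ for $u\neq0$. Every hyperplane in $V$ has the form
\[
H=\{b_1\cdot\xi_1+b_2\cdot\xi_2+b_3\cdot\xi_3=0\},
\]
where the points $b_j$ are determined up to a common translation and dilation.

\begin{theorem}\label{thm:class}
Let $d=2$, let $H$ be as above, and let $\Gamma$ be any proper subspace.
\begin{enumerate}
\item[(a)] If two of the $b_j$ coincide, then $(\Gamma,H)$ is bounded at $(3,3,3)$.
\item[(b)] Suppose that the $b_j$ are not collinear. Then $(\Gamma,H)$ is unbounded if $\Gamma\cap H$ is a nondegenerate plane, and it is bounded at $(3,3,3)$ otherwise.
\item[(c)] Suppose that $b_j=\beta_jv$ with distinct $\beta_j\in\R$, where $u,v$ are orthonormal. If $\Gamma\cap P_u$ is not a nondegenerate line, then $(\Gamma,H)$ is bounded at $(3,3,3)$. If it is a nondegenerate line spanned by $(c_1u,c_2u,c_3u)$, and $\sum_jc_j\beta_j=0$, then $(\Gamma,H)$ is unbounded.
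\end{enumerate}
\end{theorem}

Table \ref{table} collects the consequences for \eqref{sbl}.

\begin{table}[htb]
\renewcommand{\arraystretch}{1.4}
\centering
\caption{The form \eqref{sbl} on $\L^3\times\L^3\times\L^3$}\label{table}
\begin{tabular}{|c|l|l|l|}
\hline
&$\Gamma_2$&$\Gamma_1$&Result\\ \hline
1&plane&plane&bounded\\ \hline
2&hyperplane as in (a)&arbitrary&bounded\\ \hline
3&hyperplane as in (b)&$\Gamma_1\cap\Gamma_2$ a nondegenerate plane&unbounded\\ \hline
4&hyperplane as in (b)&all others&bounded\\ \hline
5&hyperplane as in (c)&$\Gamma_1\cap P_u$ not a nondegenerate line&bounded\\ \hline
6&hyperplane as in (c)&such a line, $\sum c_j\beta_j=0$&unbounded\\ \hline
7&hyperplane as in (c)&such a line, $\sum c_j\beta_j\ne0$&not decided\\ \hline
\end{tabular}
\end{table}

As an illustration, let $B$ and $B-I$ be invertible and consider
\begin{equation}\label{example}
\int_{\R^4} F_1(x+s)F_2(x+Bs)F_3(x)K_1(s_1)K_2(s_2)\,dxds
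\end{equation}
with one-dimensional kernels. Scalar $B$ fall under Case 6, and this is the counterexample of \cite{MPTT}. Every non-diagonal $B$ falls under Case 3, so unboundedness is the generic behaviour of \eqref{example}. Diagonal $B$ with distinct entries fall under Case 7. We have not been able to decide that case, and it is the only one missing from the classification.

The method also applies to some tuples of larger subspaces. Part (a) below covers the fiber-wise tensor symbols introduced in \cite{BD}. It removes the assumption made there that the sets of variables are disjoint, and it extends to three dimensions.

\begin{corollary}\label{cor}
The following tuples are bounded at $(3,3,3)$.
\begin{enumerate}
\item[(a)] For $d\le3$, every tuple of subspaces each of which is defined by the vanishing of some of the $2d$ coordinates of $(\xi_1,\xi_2)$.
\item[(b)] For any $d$, every tuple $(\Gamma,V_{U_1},\dots,V_{U_r})$ of proper subspaces.
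\end{enumerate}
\end{corollary}

Part (b) contains the tensor product of the triangular Hilbert transform with a multi-parameter paraproduct.

The main idea is to work modulo the algebra of symbols which preserve boundedness of \emph{every} trilinear form $\Lambda_m$. A symbol belongs to this algebra as soon as its scale can be read off from two of the three functions. Using this, we replace two singularities by one, until a single kernel remains. This is done in Section \ref{sec:products}. For the last kernel we need the following statement.

\begin{proposition}\label{prop:one}
Every proper subspace of $V$ is bounded at $(3,3,3)$.
\end{proposition}

Estimates of this kind were conjectured by Becker, Durcik and Lin \cite{BDL}, and are proved for odd homogeneous kernels in \cite{LLWW}. Our reduction produces general kernels, so we include a proof in Section \ref{sec:one}. It is an adaptation of \cite{OAI}, from which we take the cubic matrix energy and the idea of bounding a cyclic trace by its Hessians. We use Poisson kernels and finite differences in place of Gaussians and derivatives. Telescoping identities of this type go back to \cite{Kov,DKST}, and the passage from triangular forms to general matrices follows the idea of \cite{KTZ}.

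Theorem \ref{thm:class} is proved in Section \ref{sec:rankone}. The counterexamples use quadratic modulations, as in Fefferman \cite{Fef} and \cite{MPTT}.

\medskip
\noindent{\bf Notation.} We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on the dimension, the subspaces, the exponents and fixed cutoff functions. It never depends on the size of the matrices in Section \ref{sec:one}. Indices $j$ are read modulo $3$. A \emph{conic cutoff} is a function homogeneous of degree zero and smooth away from the origin. Neighbourhoods of subspaces are understood to be conic.

\section{Forms with one kernel}\label{sec:one}

This section proves Proposition \ref{prop:one}.

\subsection{A trace inequality}
For a positive semidefinite matrix $T$ with eigenvalues $\lambda_a$, put $E(T)=\tr T^{3/2}$ and
\[
q_T(Y)=\sum_{a,b}\frac{|Y_{ab}|^2}{\sqrt{\lambda_a}+\sqrt{\lambda_b}}
=\sup_U\Big(2\operatorname{Re}\tr(U^*Y)-\tr(U^*T^{1/2}U+UT^{1/2}U^*)\Big).
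\]
The entries of $Y$ are taken in an eigenbasis of $T$, and $0/0=0$. Since the square root is operator monotone, $q_T$ decreases as $T$ increases. Also $q_{cT}=c^{-1/2}q_T$.

If $Y$ is Hermitian and supported on the range of $T$, the divided difference formula gives $D^2E(T)[Y,Y]=\frac32q_T(Y)$. Hence, when $T$ and $T+Y$ are positive semidefinite with the same range,
\begin{equation}\label{breg}
\begin{split}
B(T,T+Y)&:=E(T+Y)-E(T)-DE(T)[Y]\\
&\phantom{:}=\tfrac32\int_0^1(1-r)q_{T+rY}(Y)\,dr\ge0 .
\end{split}
\end{equation}

\begin{lemma}\label{lem:trace}
Let $X_j,h_j$ be square matrices of the same size, with $h_j$ Hermitian, and let $Z_j$ be the block row $[X_j\ \ X_{j-1}^*]$. Then
\[
|\tr(h_1X_1h_2X_2h_3X_3)|\lesssim\max_j\|h_j\|\sum_{j=1}^3q_{Z_j^*Z_j}(Z_j^*h_jZ_j).
\]
\end{lemma}

\begin{proof}
Take singular value decompositions $X_j=U_j\Sigma_jW_j^*$, with singular values $\sigma_{j,a}$, and put $H_j=W_{j-1}^*h_jU_j$. The trace equals $\tr(H_1\Sigma_1H_2\Sigma_2H_3\Sigma_3)$. We have
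\[
Z_j^*Z_j\le2(X_j^*X_j\oplus X_{j-1}X_{j-1}^*).
\]
Using monotonicity and keeping only the block $X_{j-1}h_jX_j$, we get
\[
I_j:=\sum_{a,b}\frac{\sigma_{j-1,a}^2\sigma_{j,b}^2}{\sigma_{j-1,a}+\sigma_{j,b}}|H_j(a,b)|^2\le\sqrt2\,q_{Z_j^*Z_j}(Z_j^*h_jZ_j).
\]

Sort the nonzero singular values into the classes $[2^r,2^{r+1})$. Split the trace according to the highest class $r$ that occurs and the first $\Sigma_j$ in which it occurs. Suppose this is $\Sigma_2$, and let $\Pi_r$ project onto its class $r$. The corresponding term is at most
\[
\|H_1\|\,2^{r+1}\,\|\Sigma_1^{\le r}H_2\Pi_r\|_{\mathrm{HS}}\,\|\Pi_rH_3\Sigma_3^{\le r}\|_{\mathrm{HS}},
\]
where $\Sigma_j^{\le r}$ retains the classes up to $r$. If $\sigma<2^{r+1}$ and $\sigma'\ge2^r$, then $2^r\le3\sigma'^2/(\sigma+\sigma')$. By Cauchy--Schwarz the sum over $r$ is therefore $\lesssim\|h_1\|(I_2I_3)^{1/2}$. The other two cases are the same.
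\end{proof}

\subsection{An energy estimate}
Let $P_s$ be the Poisson kernel on $\R^k$. With $d\nu(y)=c_k|y|^{-k-1}dy$ for a suitable $c_k>0$,
\begin{equation}\label{gen}
\partial_sP_s(x)=\tfrac12\int\big(P_s(x+y)+P_s(x-y)-2P_s(x)\big)\,d\nu(y).
\end{equation}
Fix finitely many disjoint cubes $I\subset\R^k$. Let $G_1,G_2,G_3$ be functions on $\R^{2k}$ which are constant on each $I\times I'$, vanish elsewhere, and satisfy $\|G_j\|_3\le1$. For $z=(z_1,z_2,z_3)\in\R^{3k}$ define
\[
u(z,s)=\int\prod_{j=1}^3G_j(x_j,x_{j+1})P_s(x_j-z_j)\,dx,\qquad w(z,s)=P_s(z_1+z_2+z_3).
\]
Let $\delta^j_y$ be the difference operator with step $y$ in the variable $z_j$.

\begin{lemma}\label{lem:energy}
We have
\[
\int_0^\infty\int_{|y|\le s}\int w\,|\delta_y^1\delta_y^2\delta_y^3u|\,dz\,\frac{dy}{s^k}\,\frac{ds}s\lesssim1 .
\]
\end{lemma}

\begin{proof}
Regard $G_j$ as a matrix indexed by the cubes. Let $D_j$ be the diagonal matrix with entries $\int_IP_s(x-z_j)dx$, and put
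\[
X_j=D_j^{1/2}G_jD_{j+1}^{1/2},\qquad h_j=D_j^{-1}\delta^j_yD_j .
\]
Then $\delta_y^1\delta_y^2\delta_y^3u=\tr(h_1X_1h_2X_2h_3X_3)$, and $\|h_j\|\lesssim1$ for $|y|\le s$.

Consider the energy $e(z,s)=E(Z_1^*Z_1)=E(Z_1Z_1^*)$. It is smooth because $Z_1$ has constant rank. The matrix $Z_1^*Z_1$ is linear in $D_1$. Moreover $Z_1Z_1^*=S+S'$, where $S=X_1X_1^*$ is linear in $D_2$ and $S'=X_3^*X_3$ is linear in $D_3$. In each case the range does not depend on the positive matrix $D_i$ being varied.

Let $B_i(z,y,s)\ge0$ be the quantity \eqref{breg} obtained by replacing $z_i$ with $z_i+y$. For $|y|\le s$, monotonicity and homogeneity of $q$ give $q_{Z_1^*Z_1}(Z_1^*h_1Z_1)\lesssim B_1$. By Lemma \ref{lem:trace} and cyclic symmetry it suffices to prove
\begin{equation}\label{goal}
\iiint wB_1\,dz\,d\nu(y)\,ds\lesssim1 .
\end{equation}

We first record bounds that justify the calculation. From $E(T)\le(\tr T)^{3/2}$ and Jensen's inequality,
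\[
e\lesssim|G_1|^3*(P_s\otimes P_s)(z_1,z_2)+|G_3|^3*(P_s\otimes P_s)(z_3,z_1).
\]
Each summand omits a variable, in which $w$ has integral one. Thus $\int we\,dz\lesssim1$, and the same holds for all translates of $e$. We always have $B_i\le \delta_y^ie+\frac52e$. If $-T\le Y\le T$, then $|DE(T)[Y]|+q_T(Y)\lesssim E(T)$. Since $|\partial^\alpha P_s|\lesssim s^{-|\alpha|}P_s$, it follows that $B_i$ and $(\delta^i_y+\delta^i_{-y})e$ are $O(|y|^2s^{-2}e)$ for $|y|\le s$. So for fixed $s$ the integrals below converge absolutely.

By \eqref{gen} and the chain rule,
\begin{equation}\label{ito}
\partial_se=\sum_{i=1}^3\int\Big(\tfrac12(\delta_y^i+\delta_{-y}^i)e-B_i\Big)d\nu(y).
\end{equation}
Since $w$ depends on $z$ only through $z_1+z_2+z_3$, a change of variables gives, for each $i$,
\[
\int w\,(\delta_y^i+\delta^i_{-y})e\,dz=-\int w\,\delta_y^2\delta_{-y}^3e\,dz .
\]
The derivative of $w$ in $s$ contributes a fourth term of the same form. Therefore
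\begin{equation}\label{tel}
\sum_{i=1}^3\iint wB_i\,dz\,d\nu=-\frac{d}{ds}\int we\,dz-2\iint w\,\delta_y^2\delta_{-y}^3e\,dz\,d\nu .
\end{equation}
The first term on the right has bounded integral over every compact interval of scales.

For the second term put $Y=\delta^2_yS$ and $Y'=\delta^3_{-y}S'$. Then
\[
\delta_y^2\delta_{-y}^3e=\int_0^1\!\!\int_0^1D^2E(S+rY+S'+r'Y')[Y,Y']\,dr\,dr' .
\]
Cauchy--Schwarz for the Hessian and monotonicity of $q$ bound its modulus by
\[
\tfrac34\int_0^1q_{S+rY}(Y)\,dr+\tfrac34\int_0^1q_{S'+rY'}(Y')\,dr .
\]
The first summand equals $\frac12\big(B(S,S+Y)+B(S+Y,S)\big)$. It does not depend on $z_3$, so integration in $z_3$ removes $w$. Its two terms have the same integral in $dz_2\,d\nu(y)$.

Now apply \eqref{ito} to $E(S)$, that is, with $G_3=0$, and integrate in $z_1,z_2$. The differences have integral zero, so
\[
\iint B(S,S+Y)\,dz_1dz_2\,d\nu\le-\frac d{ds}\int E(S)\,dz_1dz_2 .
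\]
Since $0\le\int E(S)\,dz_1dz_2\le\|G_1\|_3^3$, the integral of the left side in $s$ is at most one. The summand with $S'$ is treated in the same way. Integrating \eqref{tel} in $s$ proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:one}}
Write $m(\xi)=\sigma(\sum_jA_j^T\xi_j)$, where the $A_j$ are $d\times k$ matrices, $k$ is the codimension of $\Gamma$, and $\sigma$ is a Mikhlin symbol on $\R^k$. Normalize $\|\sigma\|_{k+1}\le1$. By smooth truncation and dominated convergence we may assume that $\sigma$ has compact support away from the origin. With $K=\widehat\sigma$,
\[
\Lambda_m(F_1,F_2,F_3)=\iint\prod_jF_j(x+A_jt)K(t)\,dxdt .
\]
We first show that
\begin{equation}\label{tri}
\Big|\int\prod_{j=1}^3G_j(x_j,x_{j+1})\,K(x_1+x_2+x_3)\,dx\Big|\lesssim\prod_j\|G_j\|_3 .
\end{equation}
By density and homogeneity we may take the $G_j$ as in Lemma \ref{lem:energy}. Choose a radial $\psi\in C_c^\infty(\R^k\setminus\{0\})$ with
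\[
\int_0^\infty\int_{|y|\le s}\psi(s\tau)|e^{2\pi iy\cdot\tau}-1|^6\frac{dy}{s^k}\frac{ds}s=1\qquad(\tau\ne0).
\]
This is possible because the left side is invariant under rotations and dilations of $\tau$. Define $\phi_{s,y}$ by
\[
\widehat{\phi_{s,y}}(\tau)=\widehat K(\tau)\psi(s\tau)e^{6\pi s|\tau|}(e^{2\pi iy\cdot\tau}-1)^3 .
\]
Integration by parts gives $|\phi_{s,y}|\lesssim P_s$ for $|y|\le s$. The integral
\[
\int\phi_{s,y}(z_1+z_2+z_3)\,\delta_y^1\delta_y^2\delta_y^3u\,dz
\]
is the form in \eqref{tri} for the kernel whose Fourier transform is $\widehat K(\tau)\psi(s\tau)|e^{2\pi iy\cdot\tau}-1|^6$. Integrating in $y$ and $s$ and using Lemma \ref{lem:energy}, we obtain \eqref{tri}.

For $y\in\R^d$ put $t=x_1+x_2+x_3$ and $x=y-\sum_iA_ix_{i+2}$. Then $x+A_jt$ does not depend on $x_{j+2}$. Let $\Omega$ be a ball about the origin in $\R^k$, and apply \eqref{tri} to
\[
G_j(x_j,x_{j+1})=F_j(x+A_jt)1_\Omega(x_j)1_\Omega(x_{j+1}).
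\]
Integration in $y$ and H\"older's inequality give
\[
\Big|\iint\prod_jF_j(x+A_jt)K(t)\,(1_\Omega*1_\Omega*1_\Omega)(t)\,dxdt\Big|\lesssim|\Omega|^2\prod_j\|F_j\|_3 .
\]
As the radius grows, $|\Omega|^{-2}1_\Omega*1_\Omega*1_\Omega$ converges boundedly to a positive constant. This finishes the proof. \qed

\section{Forms with several kernels}\label{sec:products}

Throughout this section $p$ is fixed, with $2<p_1,p_2,p_3<\infty$. We write $\|\Lambda_m\|$ for the norm of the form at $p$.

\subsection{Symbols that preserve boundedness}
Let $\A$ be the algebra of bounded functions $a$ on $V$ for which
\[
\|\Lambda_{am}\|\le C\|\Lambda_m\|\qquad\text{for all bounded }m,
\]
normed by the best constant. By the Mikhlin theorem, applied on fibers, $\A$ contains every Mikhlin symbol in a linear image of a single $\xi_j$. Whenever we assert below that a function lies in $\A$ or in some $\M(\Gamma)$, the proof bounds each relevant norm by finitely many seminorms of the given symbols.

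Given $\Gamma$, the projection $\pi_j$ induces a map
\[
\ell_j:V/\Gamma\to\R^d/\pi_j\Gamma .
\]
Thus $\ell_j(\zeta)$ is the part of $\zeta$ which is determined by $\xi_j$ alone. In the rest of the paper we put
\[
Z_j=\ker\ell_{j+1}\cap\ker\ell_{j+2}.
\]

\begin{lemma}\label{lem:alg}
Let $c\in\M(\Gamma)$, and let $\lambda,\lambda'$ be linear functionals which factor through $\ell_i$ and $\ell_j$ respectively, where $i\ne j$. Then $a=\lambda\lambda'c/|\zeta|^2$ belongs to $\A$. Consequently, $\A$ contains every element of $\M(\Gamma)$ which vanishes on a fixed neighbourhood of $Z_1\cup Z_2\cup Z_3$.
\end{lemma}

\begin{proof}
Let $i=1$ and $j=2$. Take a smooth dyadic partition of unity $\sum_k\psi(2^{-k}\zeta)=1$. Choose $\theta\in C_c^\infty(\R)$ with $\theta(r)=r$ on a large interval about the origin. Then
\[
a=\sum_{k\in\Z}\theta(2^{-k}\lambda)\theta(2^{-k}\lambda')c_k(2^{-k}\zeta),\qquad c_k(\zeta)=c(2^k\zeta)\psi(\zeta)|\zeta|^{-2}.
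\]
With $n=\dim V/\Gamma$ and $\omega(y)=(1+|y|)^{-n-1}$, we have $|\widehat{c_k}|\lesssim\|c\|_{n+1}\,\omega$.

Since $\xi_1,\xi_2$ are coordinates on $V$, there are matrices $C_1,C_2$ with $y\cdot\zeta=C_1y\cdot\xi_1+C_2y\cdot\xi_2$. Let $f_k$ and $g_k$ be obtained from $F_1$ and $F_2$ by the multipliers $\theta(2^{-k}\lambda)$ and $\theta(2^{-k}\lambda')$. Fourier inversion gives
\[
\Lambda_{am}(F_1,F_2,F_3)=\sum_k\int\widehat{c_k}(y)\,\Lambda_m\big(f_k(\cdot+2^{-k}C_1y),\,g_k(\cdot+2^{-k}C_2y),\,F_3\big)\,dy .
\]
The third function is the same in every term. Random signs and Khintchine's inequality show that
\[
\Big|\sum_\iota\Lambda_m(f^\iota,g^\iota,F_3)\Big|\lesssim\|\Lambda_m\|\,\|(f^\iota)\|_{\L^{p_1}(\ell^2)}\|(g^\iota)\|_{\L^{p_2}(\ell^2)}\|F_3\|_{p_3}.
\]
By Riemann sums this extends to our sum of integrals. It remains to show
\[
\Big\|\sum_k\int|f_k(\cdot+2^{-k}C_1y)|^2\omega(y)\,dy\Big\|_{p_1/2}\lesssim\|F_1\|_{p_1}^2,
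\]
and the same for $g_k$. Pairing the function on the left with $h\ge0$ gives at most
\[
\int\sum_k|f_k(x)|^2\,\sup_l\int h(x-2^{-l}C_1y)\,\omega(y)\,dy\,dx .
\]
The supremum is dominated by the Hardy--Littlewood maximal function of $h$ along the range of $C_1$, or by $h$ itself if $C_1=0$. It is therefore bounded on $\L^{(p_1/2)'}$. Since $\theta(0)=0$, the Littlewood--Paley inequality finishes the estimate.

For the last assertion, multiply and divide the symbol by $\sum_{i<j}|\ell_i|^2|\ell_j|^2$, which is comparable to $|\zeta|^4$ on its support. This writes it as a finite sum of symbols of the type just treated.
\end{proof}

If $\Gamma=V_U$, then $\ell_1+\ell_2+\ell_3=0$ and every $Z_j$ is trivial. Hence
\begin{equation}\label{para}
\M(V_U)\subset\A\qquad\text{for every proper subspace }U\subset\R^d .
\end{equation}

\subsection{Removing a singularity}
Call a nested pair $\Gamma\subset\Gamma'$ \emph{reducible} if the following holds for every tuple $\mathbf\Gamma$, possibly empty: when $(\Gamma,\mathbf\Gamma)$ and $(\Gamma',\mathbf\Gamma)$ are bounded at $p$, so is $(\Gamma,\Gamma',\mathbf\Gamma)$.

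\begin{lemma}\label{lem:red}
Let $W=\Gamma'/\Gamma$, and let $\ell_j,Z_j$ be associated with $\Gamma$. The pair is reducible if one of the following holds, after a permutation of the three indices.
\begin{enumerate}
\item[(i)] $\Gamma=\Gamma'$, or $\M(\Gamma)\subset\A$, or $\M(\Gamma')\subset\A$.
\item[(ii)] $\ell_3$ is injective on $W$.
\item[(iii)] $W\cap Z_1=W\cap Z_2=\{0\}$, and either $W\cap Z_3=\{0\}$ or $\ell_3$ is injective on $Z_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (i) is immediate, so assume $W\ne\{0\}$. Let $m\in\M(\Gamma)$ and $m'\in\M(\Gamma')$. Let $\chi$ be a conic cutoff on $V/\Gamma$ which equals one near $W$ and is supported in a narrow cone about $W$. Then $(1-\chi)m'\in\M(\Gamma)$. For any $M\in\A$,
\begin{equation}\label{split}
mm'=Mm'+m(1-\chi)m'-M(1-\chi)m'+\chi(m-M)m' .
\end{equation}
Each of the first three terms is an element of $\A$ times an element of $\M(\Gamma)$ or $\M(\Gamma')$. We choose $M$ so that the last term is an absolutely convergent average of such products.

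{\bf Case (ii).} There is a linear projection $\rho$ of $V/\Gamma$ onto $W$ whose kernel contains $\ker\ell_3$. Then $\rho\zeta$ depends only on $\xi_3$, so $M=m\circ\rho$ lies in $\A$. The variable $\mu=\zeta-\rho\zeta$ is a coordinate on $V/\Gamma'$. Integrating the gradient of $m$ from $\rho\zeta$ to $\zeta$, we write $\chi(m-M)$ as a finite sum of terms $\mu_\nu c/|\zeta|$. Here $\mu_\nu$ is a component of $\mu$, and $c\in\M(\Gamma)$ is supported where $|\mu|\le|\rho\zeta|$.

A dyadic decomposition gives
\[
\frac{\mu_\nu c}{|\zeta|}=\sum_k\varphi(2^{-k}\rho\zeta)\,\theta(2^{-k}\mu)\,c_k(2^{-k}\zeta),
\]
where $\varphi\in C_c^\infty(W\setminus\{0\})$, the function $\theta$ is smooth and compactly supported with $\theta(0)=0$, and the $c_k$ form a bounded family in $C_c^\infty$. For independent random signs $\epsilon_k$ define
\begin{align*}
a_{y,\epsilon}&=\sum_k\epsilon_k\,\widehat{c_k}(y)\,\varphi(2^{-k}\rho\zeta)\,e^{2\pi i2^{-k}y\cdot\rho\zeta},\\
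b_{y,\epsilon}&=\sum_k\epsilon_k\,\theta(2^{-k}\mu)\,e^{2\pi i2^{-k}y\cdot\mu}.
\end{align*}
Then
\[
\frac{\mu_\nu c}{|\zeta|}\,m'=\int\mathbb E_\epsilon\big[a_{y,\epsilon}\,(b_{y,\epsilon}m')\big]\,dy .
\]
The function $a_{y,\epsilon}$ is a Mikhlin symbol in $\rho\zeta$, and its norm in $\A$ decays faster than any power of $|y|$. Because $\theta(0)=0$, the function $b_{y,\epsilon}$ lies in $\M(\Gamma')$, with $\|b_{y,\epsilon}\|_N\le C_N(1+|y|)^N$. This is the required representation.

{\bf Case (iii).} If $W\cap Z_3=\{0\}$, take $M=0$. Then $\chi m\in\A$ by Lemma \ref{lem:alg}.

Otherwise let $\rho$ be a projection onto $Z_3$ whose kernel contains $\ker\ell_3$, and again take $M=m\circ\rho\in\A$. Let $\chi_0$ be a conic cutoff which equals one near $Z_3$ and is supported where $|\zeta|\lesssim|\rho\zeta|$. Write
\[
\chi(m-M)=\chi(1-\chi_0)m-M\chi(1-\chi_0)+\chi\chi_0(m-M).
\]
The function $\chi(1-\chi_0)$ vanishes near every $Z_j$, so the first two terms lie in $\A$.

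As in Case (ii), the third term is a sum of terms $\mu_\nu c/|\zeta|$, with $c$ supported in the support of $\chi_0$. Each $\mu_\nu$ vanishes on $Z_3=\ker\ell_1\cap\ker\ell_2$. It is therefore the sum of a functional of $\ell_1$ and a functional of $\ell_2$. Multiplying and dividing by $|\rho\zeta|^2$ supplies a functional of $\ell_3$ as a further factor. Lemma \ref{lem:alg} now gives $\chi(m-M)\in\A$.
\end{proof}

\begin{lemma}\label{lem:ind}
Let $\mathcal F$ be a family of proper subspaces which is closed under intersection. Suppose that each member is bounded at $p$ and that each nested pair in $\mathcal F$ is reducible. Then every finite tuple from $\mathcal F$ is bounded at $p$.
\end{lemma}

\begin{proof}
We induct on the length of the tuple $(\Gamma_1,\Gamma_2,\mathbf\Gamma)$. Put $\Gamma_0=\Gamma_1\cap\Gamma_2$. Choose a conic cutoff $\chi$ on $V/\Gamma_0$ which equals one near $\Gamma_1/\Gamma_0$ and zero near $\Gamma_2/\Gamma_0$. In
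\[
m_1m_2=(\chi m_2)\,m_1+((1-\chi)m_1)\,m_2
\]
both factors in parentheses belong to $\M(\Gamma_0)$. It therefore suffices to bound $(\Gamma_0,\Gamma_1,\mathbf\Gamma)$ and $(\Gamma_0,\Gamma_2,\mathbf\Gamma)$. These are bounded by reducibility and the induction hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}
We show that every nested pair $\Gamma\subsetneq\Gamma'$ with $\dim\Gamma'\le2$ is reducible. If $\Gamma=\{0\}$, use \eqref{para}. Otherwise $\Gamma$ is a line and $\Gamma'$ is a plane. If some $\ell_j$ does not vanish on the line $W$, then (ii) holds.

In the remaining case $\pi_j\Gamma'=\pi_j\Gamma$ for all $j$. If $(u_1,u_2,u_3)$ spans $\Gamma$, this means that $\Gamma'\subset V\cap(\R u_1\times\R u_2\times\R u_3)$. That intersection is two-dimensional only if the $u_j$ are nonzero multiples of one vector $u$. Then $\Gamma'=P_u$, and \eqref{para} applies again. Lemma \ref{lem:ind} and Proposition \ref{prop:one} now give the first assertion.

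For the second assertion we need that, for $d=2$, each single subspace of dimension at most two is bounded whenever $2<p_1,p_2,p_3<\infty$. This follows from known results. The subspaces $\{0\}$ and $P_u$ are covered by \eqref{para}.

Suppose that no $\pi_j$ is injective on a plane. Then the determinant vanishes on the span of $\pi_1$ and $\pi_2$ restricted to it. These maps have no common kernel, so their ranges lie in a common line and the plane is some $P_u$. Any other plane is, after a permutation, of the form $\{\xi_1+B^T\xi_2=0\}$. The corresponding forms
\[
\int_{\R^4}F_1(x+t)F_2(x+Bt)F_3(x)K(t)\,dxdt
\]
are bounded in our range by \cite{Kov} if $B$ has spectrum $\{0,1\}$, and by \cite{DT} otherwise.

A degenerate line gives, after a permutation and a rotation, a Mikhlin symbol in both frequencies of $F_1$ and the first frequency of $F_2$. Such forms are bounded in our range by \cite[Theorem 3]{BD}. Finally, identify $\R^2$ with $\mathbb C$. A nondegenerate line spanned by $(u_1,u_2,u_3)$ lies in the plane $P=\{(u_1z,u_2z,u_3z):z\in\mathbb C\}$, and its symbols satisfy $|\partial^\alpha m|\le C_\alpha\operatorname{dist}(\xi,P)^{-|\alpha|}$. Such symbols are bounded in our range by the conformal case of the main theorem of \cite{FST}. \qed

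\subsection{Proof of Corollary \ref{cor}}
Part (b) follows from \eqref{para} and Proposition \ref{prop:one}.

For (a), let $\Gamma_S$ be defined by the vanishing of the coordinates $\xi_{j,i}$ with $(j,i)$ in a nonempty set $S\subset\{1,2\}\times\{1,\dots,d\}$. These subspaces are closed under intersection. Consider a pair $\Gamma_S\subset\Gamma_{S'}$, so that $S'\subset S$.

If only one value of $i$ occurs in $S'$, then $\M(\Gamma_{S'})\subset\A$, by the Mikhlin theorem or by \eqref{para}. Suppose that at least two values occur. Call $(j,i)\in S$ \emph{single} if $(3-j,i)\notin S$. We have $Z_3=\{0\}$. For $j=1,2$ the space $Z_j$ is spanned by the single coordinates $(j,i)$, and $\ell_j$ is injective on it.

The space $W$ is spanned by the coordinates in $S\setminus S'$. If such a coordinate $(j,i)$ is single, then $i$ does not occur in $S'$. As $d\le3$, there is at most one coordinate of this kind. Thus (iii) holds, and Lemma \ref{lem:ind} applies. \qed

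\section{Kernels of rank one}\label{sec:rankone}

This section proves Theorem \ref{thm:class}. Here $d=2$.

\subsection{The bounded cases}
Call a hyperplane \emph{trivial} if it is of the form $\{b\cdot\xi_j=0\}$, that is, if two of its three points coincide. The symbols of a trivial hyperplane lie in $\A$, so (a) follows from Proposition \ref{prop:one}. Every nontrivial hyperplane is mapped onto $\R^2$ by each $\pi_j$.

Now let $H$ be nontrivial, let $(\Gamma,H)$ be one of the pairs claimed to be bounded in (b) or (c), and put $\Gamma_0=\Gamma\cap H$. By Lemma \ref{lem:ind} and Proposition \ref{prop:one}, it suffices to show that $\Gamma_0\subset\Gamma$ and $\Gamma_0\subset H$ are reducible. This is clear if $\Gamma_0$ is $\{0\}$ or $H$.

{\bf The case of a plane.} If $\Gamma_0$ is a plane, it is degenerate. In (b) this is the hypothesis. In (c) the planes $\Gamma_0$ and $P_u$ both lie in $H$, so they meet at least in a line. By hypothesis they then coincide or meet in a degenerate line.

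Thus $\pi_j\Gamma_0\ne\R^2$ for some $j$. For every nontrivial hyperplane $H'\supset\Gamma_0$, the map $\ell_j$ is then nonzero on the line $H'/\Gamma_0$, so (ii) holds. If $\Gamma$ is a trivial hyperplane or equals $\Gamma_0$, then (i) holds.

{\bf The case of a line.} Let $\Gamma_0$ be spanned by $(u_1,u_2,u_3)$. Then $\dim\Gamma\le2$, so $\Gamma_0\subset\Gamma$ is reducible by Section \ref{sec:mainproof}. For $W=H/\Gamma_0$ there are three possibilities.

Suppose that some $u_j$ vanishes, say $u_3$. Then $\ker\ell_3$ is the line $\{\xi_3=0\}/\Gamma_0$. It does not lie in $W$, since $H$ is nontrivial. So (ii) holds.

Suppose that the $u_j$ span $\R^2$. Then $\ell_1,\ell_2,\ell_3$ are coordinates on $V/\Gamma_0$ and the $Z_j$ are the coordinate axes. The plane $W$ contains at most one axis, since otherwise $H$ would be trivial. So (iii) holds.

Suppose finally that the $u_j$ are nonzero multiples of a unit vector $u$. Then each $Z_j$ is the line $P_u/\Gamma_0$. If it lay in $W$, the numbers $b_j\cdot u$ would all be equal. We would then be in case (c) with $\Gamma\cap P_u=\Gamma_0$ a nondegenerate line, which is excluded. So (iii) holds again.

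\subsection{Counterexamples}
Both negative statements come from one construction.

\begin{lemma}\label{lem:chirp}
Let $U$ be the span of $b_1,b_2,b_3$. Suppose that there are real symmetric matrices $Q_1,Q_2,Q_3$ with
\begin{equation}\label{Q}
\sum_jQ_j=0,\qquad\sum_jQ_jb_j=0,\qquad\sum_jQ_jb_j\cdot b_j=0,
\end{equation}
such that $(Q_jx)_j\in\Gamma$ for all $x\in U$, while $(Q_jb_j)_j\notin\Gamma$. Then $(\Gamma,H)$ is unbounded.
\end{lemma}

\begin{proof}
Write $\Gamma$ as the kernel of a surjection $\mathcal L\xi=\sum_jA_j^T\xi_j$ from $V$ to $\R^k$. Put $Sx=\mathcal L((Q_jx)_j)$ and $c=\mathcal L((Q_jb_j)_j)$. Then $S$ vanishes on $U$ and $c\ne0$.

Let $\varphi$ be smooth and nonincreasing, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Set
\[
\chi_n(r)=\varphi(2^{-n}r)-\varphi(2^nr),\qquad\sigma_n(\tau)=\frac{c\cdot\tau}{|\tau|}\chi_n(|\tau|),\qquad K_n(t)=\frac{\chi_n(|t|)}t .
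\]
The symbols $m_1(\xi)=\sigma_n(\mathcal L\xi/\lambda)$ and $m_2(\xi)=\widehat{K_n}(-\sum_jb_j\cdot\xi_j)$ are bounded in $\M(\Gamma)$ and $\M(H)$, uniformly in $n\ge1$ and $\lambda>0$.

Take $F_j(x)=G(x)e^{\pi i\lambda Q_jx\cdot x}$ with a nonzero $G\in C_c^\infty(\R^2)$, $G\ge0$. Then
\[
\Lambda_{m_1m_2}(F_1,F_2,F_3)=\iiint\prod_jF_j(x+b_jt+A_js/\lambda)\,\widehat{\sigma_n}(s)K_n(t)\,dxdsdt .
\]
By \eqref{Q}, the total phase of the product is $2\pi s\cdot(Sx+tc)+O(|s|^2/\lambda)$. Suppose that \eqref{bdd} holds for some $p$. Letting $\lambda\to\infty$ gives
\[
\Big|\iint\prod_jG(x+b_jt)\,\sigma_n(Sx+tc)K_n(t)\,dxdt\Big|\le C\prod_j\|G\|_{p_j},
\]
with $C$ independent of $n$ and $G$.

Compress $G$ by a factor $\varepsilon$ in the directions orthogonal to $U$. Since $\sum_j1/p_j=1$, the only effect on this inequality is to replace $S$ by $\varepsilon S$. Letting $\varepsilon\to0$ yields
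\[
|c|\iint\prod_jG(x+b_jt)\,\frac{\chi_n(|tc|)\chi_n(|t|)}{|t|}\,dxdt\le C\prod_j\|G\|_{p_j}.
\]
The left side tends to infinity with $n$, which is a contradiction.
\end{proof}

{\bf Case (b).} Normalize $b_3=0$ and write $b_1=v$. The nondegenerate plane $P=\Gamma\cap H$ has the form $\{\xi_1+B^T\xi_2=0\}$, with $B$ and $B-I$ invertible. From $P\subset H$ we get $b_2=Bv$, so $v$ and $Bv$ are linearly independent.

The symmetric $2\times2$ matrices form a three-dimensional space. It therefore contains some $q\ne0$ satisfying the two linear conditions
\[
qB=B^Tq,\qquad qv\cdot v=0 .
\]
We have $qv\ne0$, since otherwise $qBv=B^Tqv=0$ and $q$ would vanish. Put $Q=q(B^2-B)^{-1}$ and
\[
Q_1=-QB,\qquad Q_2=Q,\qquad Q_3=Q(B-I).
\]
These matrices are symmetric, because $q$ times any polynomial in $B$ is symmetric. The first two identities in \eqref{Q} are immediate, and the third sum equals $qv\cdot v=0$.

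Since $Q_1+B^TQ_2=0$, we have $(Q_jx)_j\in P$ for every $x$. The point $(Q_jb_j)_j$ lies in $H$ by \eqref{Q}. It does not lie in $P$, because $Q_1b_1+B^TQ_2b_2=qv\ne0$. Hence it does not lie in $\Gamma$, and Lemma \ref{lem:chirp} applies.

{\bf Case (c).} Take $Q_j=c_j(uv^T+vu^T)$. The identities \eqref{Q} follow from $\sum c_j=\sum c_j\beta_j=0$ and $u\cdot v=0$. Here $U=\R v$ and $(Q_jv)_j=(c_ju)_j\in\Gamma$. The point $(Q_jb_j)_j=(c_j\beta_ju)_j$ lies in $P_u$. It is not a multiple of $(c_ju)_j$, since the $c_j$ are nonzero and the $\beta_j$ are distinct. So it does not lie in $\Gamma$, and Lemma \ref{lem:chirp} applies. This completes the proof of Theorem \ref{thm:class}. \qed

\end{document}
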